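\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Nloc}{N_{\operatorname{loc}}}
\newcommand{\Nglob}{N_{\operatorname{glob}}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\Nm}{Nm}

\title{Random binary quadratic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that almost all locally soluble equations
$ax^2+bxy+cy^2+dx+ey+f=0$ have no integer solution, even if only hyperbolas
are counted. An equation with coefficients of size at most $H$ has an integer
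solution with probability $O((\log H)^{\sqrt2-2})$. Under a hypothesis of
Cohen--Lenstra type, we show that this exponent is best possible.
\end{abstract}

\maketitle

\section{Introduction}
Let
\[
  Q(x,y)=ax^2+bxy+cy^2+dx+ey+f
\]
be a polynomial with integer coefficients. The equation $Q=0$ is called
\emph{locally soluble} if it has a real solution and a solution over $\ZZ_p$
for every prime $p$. This is necessary for an integer solution to exist, and
the \emph{integral Hasse principle} asserts that it is sufficient. The
principle can fail, a classical example being
\[
  x^2-34y^2+1=0.
\]
Lagrange and Gauss showed how to decide whether a given equation has an
integer solution, and for hyperbolas all failures are explained by the
Brauer--Manin obstruction (see \cite{Harari}, \cite{WeiXu}). Here we ask how
common the failures are.

This question has been studied for many other families of equations (see for
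example \cite{AB}, \cite{BLS}, \cite{PV}). The integral Hasse principle holds
for the representation of non-zero integers by non-degenerate indefinite
quadratic forms in at least four variables \cite[Theorem 6.1]{CTX}. For
indefinite diagonal forms in three variables, Mitankin \cite{Mitankin} and
Santens \cite{Santens} showed that failures have density zero. In two
variables, the closest results concern Pell equations with one parameter.
Following work of Fouvry and Kl\"uners \cite{FK}, Koymans and Pagano
\cite{KP1} proved that about $58\%$ of the rationally soluble equations
$x^2-dy^2=-1$ with squarefree $d$ have an integer solution, and in \cite{KP2}
they found the proportion $1/2$ in a related family. For the family of all
conics, the probability of a \emph{rational} point has order
$(\log H)^{-1/2}$ when the coefficients are bounded by $H$. This is due to
Serre \cite{Serre} and Hooley \cite{Hooley}, and an asymptotic formula was
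recently found by Gamburd, Ghosh, Sarnak and Whang \cite{GGSW}. We know of no
better upper bound in the literature for the probability of an integer point.

We show that in the family of all conics the integral Hasse principle fails
with probability one. Write $|Q|$ for the largest absolute value of a
coefficient of $Q$, and put $D=b^2-4ac$. An ellipse may miss the integer
lattice merely because it is bounded, so the case of interest is $D>0$. Let
\[
  \Nloc(H)=\#\{Q: |Q|\le H,\ D>0,\ Q=0\text{ is locally soluble}\}
\]
and
\[
  \Nglob(H)=\#\{Q: |Q|\le H,\ D>0,\ Q=0\text{ has a solution in }\ZZ^2\}.
\]
Our main result is unconditional.

\begin{thm}\label{thm:main}
As $H\to\infty$, we have
\[
  \frac{\Nglob(H)}{\Nloc(H)}\ll(\log H)^{\sqrt2-3/2}.
\]
In particular, this ratio tends to zero.
\end{thm}

Theorem \ref{thm:main} is obtained by combining the bounds
\[
  \Nloc(H)\gg\frac{H^6}{(\log H)^{1/2}},\qquad
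  \Nglob(H)\ll\frac{H^6}{(\log H)^{2-\sqrt2}}
\]
of Lemmas \ref{lem:loc} and \ref{lem:glob}, which are proved in sections
\ref{sec:local} and \ref{sec:global}. The second bound holds for either sign
of $D$, and it remains true if the solutions may have denominators composed of
a fixed finite set of primes. So Theorem \ref{thm:main} extends to these
settings as well.

The proof sorts the equations by their quadratic part and by the discriminant
$\Delta$ of the conic. Write $\omega(n)$ for the number of distinct primes
dividing $n$. Up to translation, a typical locally soluble equation shares
these data with about $2^{\omega(D)}$ equations, of which only
$O(2^{\omega(\Delta)})$ can have an integer solution. The idea of comparing
many locally soluble equations with a limited supply of solutions also
underlies the work of Akhtari and Bhargava \cite{AB} on Thue equations. In our
case $D$ usually has about $\log\log H$ prime factors. Local solubility forces
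nearly all prime factors of $\Delta$ to split in $\QQ(\sqrt D)$, so $\Delta$
usually has only half as many.

We expect the exponent $2-\sqrt2$ to be the true one, but can prove this only
conditionally. Put
\[
  s(X)=\lfloor(\log\log X)/\sqrt2\rfloor.
\]
Among the squarefree integers $D\equiv1\pmod4$ with $X<D\le2X$ and
$\omega(D)=s(X)$, let $\theta(X)$ be the proportion for which every genus of
binary quadratic forms of discriminant $D$ consists of one class. The
frequency of such discriminants was asked about by Gauss
\cite[Art.~304]{Gauss}. The heuristics of Cohen and Lenstra \cite{CL}, as
extended by Gerth \cite{Gerth}, predict that they make up a positive
proportion of all positive fundamental discriminants. It is natural to expect
the same when $\omega(D)$ is prescribed, that is, $\theta(X)\gg1$. We need
somewhat less.

\begin{thm}\label{thm:sharp}
Suppose that $\theta(X)\ge(\log X)^{-o(1)}$ as $X\to\infty$. Then
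\[
  \Nglob(H)=H^6(\log H)^{\sqrt2-2+o(1)}\quad(H\to\infty).
\]
\end{thm}

The upper bound here is again Lemma \ref{lem:glob}, and the lower bound is
Lemma \ref{lem:sharp} in section \ref{sec:genus}. Throughout, $H$ is large,
$L=\log H$, and the letters $p$ and $q$ denote primes.

\section{Local considerations}\label{sec:local}
We first describe the equations up to translation. Write
$Q(\bx)=F(\bx)+\bl\cdot\bx+f$, where $F=ax^2+bxy+cy^2$ and $\bl=(d,e)$. Put
\[
  M=\begin{pmatrix}2a&b\\ b&2c\end{pmatrix},\qquad
  G(\bw)=cw_1^2-bw_1w_2+aw_2^2,\qquad \Delta=G(\bl)+Df,
\]
and let $B(\bv,\bw)=G(\bv+\bw)-G(\bv)-G(\bw)$. The form $G$ has discriminant
$D$, and $\nabla Q(\bx)=\bl+M\bx$. The matrix of $B$ is the adjugate of $M$,
and $\det M=-D$. This gives the identities
\begin{gather}
  B(M\bx,\bw)=-D\,\bx\cdot\bw,\qquad G(M\bx)=-DF(\bx),\label{eq:adj}\\
  G(\bl+M\bx)=\Delta-DQ(\bx),\label{eq:square}\\
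  B(\bv,\bw)^2-D\det(\bv,\bw)^2=4G(\bv)G(\bw).\label{eq:gram}
\end{gather}

Suppose that $D\ne0$. The \emph{translation class} of $Q$ consists of the
polynomials $Q(\,\cdot+\bx)$ with $\bx\in\ZZ^2$. Translation preserves $F$,
replaces $\bl$ by $\bl+M\bx$, and preserves $\Delta$ by \eqref{eq:square}.
Conversely, a triple $(F,\bl,\Delta)$ with $G(\bl)\equiv\Delta\pmod D$ comes
from exactly one $Q$. Hence the translation classes with given $F$ and
$\Delta$ are in bijection with the elements of
\[
  V_F(\Delta)=\{\bv\in\ZZ^2/M\ZZ^2: G(\bv)\equiv\Delta\pmod D\}.
\]
The congruence makes sense by \eqref{eq:adj}. We write
$\rho_F(\Delta)=\#V_F(\Delta)$, and we call an odd prime $p$ \emph{split} if
$(D/p)=1$.

\begin{lemma}\label{lem:small}
If $D\ne0$, $|F|\le H/2$ and $|\Delta|\le|D|H/2$, then every translation class
belonging to $F$ and $\Delta$ contains a polynomial with $|Q|\le H$.
\end{lemma}
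\begin{proof}
After a translation we have $\bl=M\bu$ with $\bu\in[-1/2,1/2]^2$. Then
$|d|,|e|\le3H/4$. By \eqref{eq:adj} we have $f=\Delta/D+F(\bu)$, so
$|f|\le H/2+3H/8$.
\end{proof}

\begin{lemma}\label{lem:els}
If $D>0$, $\Delta\neq0$ and every prime factor of $\Delta$ is odd and split,
then $Q=0$ is locally soluble.
\end{lemma}
\begin{proof}
There are real solutions because $F$ is indefinite. By Hensel's lemma it is
enough to find a non-singular zero modulo each prime $p$.

The ternary form obtained by homogenizing $Q$ has half-discriminant $-\Delta$.
So if $p\nmid\Delta$, it defines a smooth conic over $\mathbb F_p$, even for
$p=2$. This conic has $p+1\ge3$ points, at most two of them at infinity. An
affine point $\bx$ satisfies $G(\nabla Q(\bx))\equiv\Delta\not\equiv0\pmod p$
by \eqref{eq:square}, so it is non-singular.

If $p\mid\Delta$, then $M$ is invertible modulo $p$ and $G$ has a zero
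$\bw\not\equiv\mathbf0$ modulo $p$. By \eqref{eq:square}, the solution $\bx$
of $\bl+M\bx\equiv\bw\pmod p$ is a non-singular zero of $Q$.
\end{proof}

\begin{lemma}\label{lem:rho}
Let $D>1$ be squarefree with $D\equiv1\pmod4$. There is an integer $u$,
depending only on $F$, such that $(u/D)=1$ and
\[
  \rho_F(\Delta)=\prod_{q\mid D}\left(1+\leg{u\Delta}{q}\right)
  =\sum_{k\mid D}\leg{u\Delta}{k}
\]
whenever $(\Delta,D)=1$. Moreover, if $\bw\in\ZZ^2$ and $D\mid G(\bw)$, then
$\bw\in M\ZZ^2$.
\end{lemma}
\begin{proof}
The group $\ZZ^2/M\ZZ^2$ has squarefree order $D$, so it is generated by one
vector $\bv_0$. Put $u=G(\bv_0)$, so that $G(t\bv_0)=ut^2$. A prime dividing
both $u$ and $D$ would divide all values of $G$, hence $a$, $b$ and $c$, and
its square would divide $D$. Thus $(u,D)=1$, which gives the formula for
$\rho_F$ and the last assertion. Finally, $u$ is a square times a number $u'$
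that is primitively represented by $G$. So $D$ is a square modulo $4|u'|$, and
quadratic reciprocity gives $(u/D)=(u'/D)=1$.
\end{proof}

We shall use the following standard bound for bilinear sums of Jacobi symbols.

\begin{lemma}\label{lem:bilinear}
Let $U,y\ge1$, and let $\alpha_k,\beta_n$ be complex numbers of modulus at
most $1$, supported on odd squarefree integers. Then
\[
  \sum_{U<k\le2U}\ \sum_{y<n\le2y}\alpha_k\beta_n\leg nk
  \ll Uy\min\{U,y\}^{-1/32}.
\]
\end{lemma}
\begin{proof}
See Lemma 4 of Heath-Brown \cite{HB}.
\end{proof}

Fix $0<\eta\le1/10$, on which implied constants may depend. For Theorem
\ref{thm:main} one can take $\eta=1/10$. Let $z$ be the least power of $2$
exceeding $\exp(L^\eta)$. Put $X=H^2/16$, and let $\mathcal D$ be the set of
squarefree integers $D\equiv1\pmod4$ in $(X,2X]$. For odd squarefree $k$ put
\[
  T(k,y)=\sum_{y<p\le2y}\frac1p\leg pk.
\]
Note that $T(1,y)\gg1/L$ for $z\le y\le H^3$. We call $D\in\mathcal D$
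\emph{regular} if
\begin{equation}\label{eq:regular}
  \sum_{k\mid D,\ k>1}|T(k,y)|\le L^{-2}
\end{equation}
for every $y\in[z,H^3]$ that is a power of $2$.

\begin{lemma}\label{lem:regular}
All but $O(H^2L^{-10})$ elements of $\mathcal D$ are regular. If $F$ has
regular discriminant $D$, and $m\le H^{1/10}$ is a product of distinct split
primes, then
\begin{equation}\label{eq:largeprime}
  \sum_{\substack{H^2<p\le DH/(2m)\\ p\ \mathrm{split}}}\rho_F(mp)
  \gg\frac{H^3}{mL}.
\end{equation}
\end{lemma}
\begin{proof}
Let $z\le y\le H^3$, and let $k$ run over odd squarefree integers. For
$1<k\le L^{500}$, the Siegel--Walfisz theorem \cite[Corollary 5.29]{IK} and
partial summation give $T(k,y)\ll L^{-14}$. For $U\ge L^{500}$, Lemma
\ref{lem:bilinear} gives $\sum_{U<k\le2U}|T(k,y)|\ll UL^{-15}$. Therefore
\[
  \sum_{D\in\mathcal D}\ \sum_{k\mid D,\ k>1}|T(k,y)|
  \le2X\sum_{1<k\le2X}\frac{|T(k,y)|}{k}\ll H^2L^{-13}.
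\]
So for each of the $O(L)$ relevant $y$, the inequality \eqref{eq:regular}
fails for $O(H^2L^{-11})$ values of $D$. This proves the first assertion.

For the second, let $y$ be the power of $2$ with $XH/8<my\le XH/4$. Then
$H^2<y\le H^3$ and $2y\le DH/(2m)$. Lemma \ref{lem:rho} and
\eqref{eq:regular} give
\[
  \sum_{y<p\le2y}\rho_F(mp)\ge y\sum_{k\mid D}\leg{um}{k}T(k,y)
  \ge y\bigl(T(1,y)-L^{-2}\bigr)\gg\frac{H^3}{mL}.
\]
A prime that contributes to this sum has $(ump/D)=1$. Since $(u/D)=(m/D)=1$,
it has $(D/p)=(p/D)=1$, so it is split.
\end{proof}

We also record the distribution of $D$ modulo an odd prime $p$. Of the $p^3$
forms $F$ modulo $p$, the numbers with $(D/p)=0$, $1$ and $-1$ are
\begin{equation}\label{eq:modp}
  p^2,\qquad \tfrac12p(p^2-1)\qquad\text{and}\qquad\tfrac12p(p-1)^2,
\end{equation}
as one sees by counting products of two linear forms.

\begin{lemma}\label{lem:loc}
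We have $\Nloc(H)\gg H^6L^{-1/2}$.
\end{lemma}
\begin{proof}
For $D\in(X,2X]$, let $r(D)$ be the number of forms $F$ of discriminant $D$
with $|F|\le H/2$ and $ac\ne0$. With $\tau$ the divisor function, we have
\[
  r(D)\le2\sum_{|b|\le H,\ b^2\ne D}\tau(|b^2-D|).
\]
Hence $r(D)\ll_\varepsilon H^{1+\varepsilon}$, and Cauchy's inequality gives
$\sum_Dr(D)^2\ll H^4L^3$. By Lemma \ref{lem:regular} and Cauchy's inequality
again,
\begin{equation}\label{eq:irregular}
  \sum_{D\in\mathcal D\text{ not regular}}r(D)\ll H^3L^{-7/2}.
\end{equation}

Consider the forms in the box
\[
  H/8<a\le H/7,\qquad 0<b\le H/7,\qquad H/8<-c\le H/7.
\]
They satisfy $X<D\le2X$, and the box has volume $R\asymp H^3$. Let
$m\le H^{1/10}$ be odd and squarefree. We require that $b$ be odd and that
all prime factors of $m$ be split. By \eqref{eq:modp}, these are conditions
modulo $2m$ of density
\[
  \kappa_m=\frac12\prod_{p\mid m}\frac{1-p^{-2}}2\gg2^{-\omega(m)},
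\]
and they imply that $D\equiv1\pmod4$ and $(D,m)=1$.

Next we remove the forms for which $q^2\mid D$ for some $q\nmid2m$. The
gradient of $b^2-4ac$ vanishes modulo $q$ only at the origin, so this
condition has density at most $q^{-2}+q^{-3}$. For $q\le H^{1/5}$ we count in
residue classes modulo $2mq^2\le2H^{1/2}$. The primes $q>H^{1/5}$ account for
$O(H^{9/5})$ values of $D$, and so for $O(H^{14/5+\varepsilon})$ forms. Since
$\sum_{q\ge3}(q^{-2}+q^{-3})<1/3$, there remain at least
\[
  \bigl(\tfrac23-o(1)\bigr)\kappa_mR-O(H^{14/5+\varepsilon})
  \gg2^{-\omega(m)}H^3
\]
forms, all with $D\in\mathcal D$.

For each remaining form with regular discriminant, consider the translation
classes counted in \eqref{eq:largeprime}. They are locally soluble by Lemma
\ref{lem:els}, and each contains a polynomial with $|Q|\le H$ by Lemma
\ref{lem:small}. The number $\Delta=mp$ determines $m$ and $p$. So by
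\eqref{eq:irregular} there is a constant $c_0>0$ such that
\[
  \Nloc(H)\gg\frac{H^6}{L}\Biggl(c_0\sum_m\frac{2^{-\omega(m)}}{m}
  -O\bigl(L^{-5/2}\bigr)\Biggr),
\]
where $m$ runs over odd squarefree integers up to $H^{1/10}$. The square of
the sum over $m$ is at least $\sum_m1/m\gg L$, and the lemma follows.
\end{proof}

A locally soluble equation has a rational solution by the Hasse--Minkowski
theorem. Serre's upper bound \cite{Serre} therefore shows that Lemma
\ref{lem:loc} gives the correct order of magnitude.

\section{The density of soluble equations}\label{sec:global}
The other half of Theorem \ref{thm:main} is the following upper bound, in
which the sign of $D$ is unrestricted.

\begin{lemma}\label{lem:glob}
Let $h$ be a fixed positive integer. The number of $Q$ with $|Q|\le H$ that
have a zero in $\ZZ[1/h]^2$ is $O_h(H^6L^{\sqrt2-2})$.
\end{lemma}

We may assume that $h$ is even, and we let implied constants depend on $h$.
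By the divisor bound, $D$ is a square (possibly zero) for only
$O(H^{2+\varepsilon})$ forms $F$ with $|F|\le H$. If $D\ne0$, then the
condition $\Delta=0$ determines $f$. So after discarding
$O(H^{5+\varepsilon})$ polynomials we may assume that $D$ is not a square and
that $\Delta\ne0$.

Call $\bv\in V_F(\Delta)$ \emph{soluble} if the polynomials in its translation
class have a zero in $\ZZ[1/h]^2$. By \eqref{eq:square} this means that
\begin{equation}\label{eq:soluble}
  G(\bw)=\Delta\quad\text{for some }\bw\in\bv+M\ZZ[1/h]^2.
\end{equation}
Let $\nu_F(\Delta)$ be the number of soluble elements of $V_F(\Delta)$. The
next lemma is the source of all our counterexamples to the Hasse principle.

\begin{lemma}\label{lem:signs}
Let $t$ be the number of primes that divide $D$ but not $h\Delta$. Then
\[
  \nu_F(\Delta)\le2^{\omega(h\Delta)+2-t}\rho_F(\Delta).
\]
\end{lemma}
\begin{proof}
Let $q_1,\dots,q_t$ be these primes, which are odd. We may assume that there
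is a vector $\bw_0\in\ZZ[1/h]^2$ with $G(\bw_0)=\Delta$. For
$\bv\in V_F(\Delta)$ put
\[
  \sigma(\bv)=\left(\frac{B(\bv,\bw_0)}{2\Delta}\bmod q_i\right)_{1\le i\le t}.
\]
By \eqref{eq:adj}, the right hand side does not change when an element of
$M\ZZ[1/h]^2$ is added to $\bv$. By \eqref{eq:gram}, each of its coordinates
has square $1$. So we have a map $\sigma:V_F(\Delta)\to\{\pm1\}^t$.

Given $\epsilon\in\{\pm1\}^t$, choose an integer $j$ that is congruent to
$\epsilon_i$ modulo the exact power of $q_i$ in $D$ for each $i$, and to $1$
modulo the rest of $D$. Then $j^2\equiv1\pmod D$. Multiplication by $j$
therefore permutes $V_F(\Delta)$, and $\sigma(j\bv)=\epsilon\,\sigma(\bv)$.
It follows that every fibre of $\sigma$ has $2^{-t}\rho_F(\Delta)$ elements.

Let $\Gamma$ be the group of elements $\alpha+\beta\sqrt D$ of norm $1$ with
$\alpha,\beta\in\ZZ[1/(h\Delta)]$. Reducing $\alpha$ modulo each $q_i$ defines
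a homomorphism $\psi:\Gamma\to\{\pm1\}^t$. Suppose that $\bv$ is soluble, and
take $\bw$ as in \eqref{eq:soluble}. By \eqref{eq:gram}, the number
\[
  \gamma=\frac{B(\bw,\bw_0)+\det(\bw,\bw_0)\sqrt D}{2\Delta}
\]
belongs to $\Gamma$, and $\sigma(\bv)=\psi(\gamma)$. Thus
$\nu_F(\Delta)\le2^{-t}\rho_F(\Delta)\,\#\psi(\Gamma)$.

To bound $\#\psi(\Gamma)$, choose one prime ideal of $\QQ(\sqrt D)$ above each
prime factor of $h\Delta$. The valuations at these ideals give a homomorphism
$\Gamma\to\ZZ^{\omega(h\Delta)}$. An element of the kernel has norm $1$, so
its valuations at the conjugate ideals vanish too, and it is a unit of the
ring of integers. The unit group has at most two generators, and so has any
subgroup of it. Hence $\Gamma$ has at most $\omega(h\Delta)+2$ generators, and
$\#\psi(\Gamma)\le2^{\omega(h\Delta)+2}$.
\end{proof}

\begin{rem*}
The equation $x^2+xy-16y^2+14y-3=0$ has $D=65$ and $\Delta=1$, so it is
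locally soluble by Lemma \ref{lem:els}. With $\bw_0=(0,1)$, its signs at $5$
and $13$ are $-1$ and $1$. An integer solution would make $\gamma$ a unit of
norm $1$, so that $\gamma=\pm(129+16\sqrt{65})^j$. These units have equal
signs at $5$ and $13$, so there is no integer solution.
\end{rem*}

To sum over $\Delta$ we use a special case of Shiu's theorem.

\begin{lemma}\label{lem:shiu}
Let $g$ be multiplicative with $0\le g(p^j)\le2$ for all prime powers $p^j$.
Let $x$ be large, $x^{1/4}<y\le x$, $1\le k<y^{3/4}$ and $(n_0,k)=1$. Then
\[
  \sum_{\substack{x-y<n\le x\\ n\equiv n_0\ (\mathrm{mod}\ k)}}g(n)
  \ll\frac{y}{\phi(k)\log x}
  \exp\Biggl(\sum_{p\le x,\ p\nmid k}\frac{g(p)}p\Biggr),
\]
with an absolute implied constant.
\end{lemma}
\begin{proof}
See Theorem 1 of \cite{Shiu}.
\end{proof}

We turn to the proof of Lemma \ref{lem:glob}. Fix $F$ with $|F|\le H$, so that
$|D|\le5H^2$. Let $N_F$ be the number of polynomials still to be counted that
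have quadratic part $F$.

Suppose that $|Q|\le H$, and let $\bw=\bl+M\bu$ with $\bu\in[0,1)^2$. Then
$|Q(\bu)|\le6H$, so by \eqref{eq:square} the point $\bw$ lies in
\[
  \Omega_\Delta=\{\bw\in[-4H,4H]^2:|G(\bw)-\Delta|\le6|D|H\}.
\]
The parallelograms $\bl+M[0,1)^2$ have area $|D|$, and they are disjoint as
$Q$ runs through one translation class. So each class contains at most
$\operatorname{area}(\Omega_\Delta)/|D|$ polynomials with $|Q|\le H$. Summing
over the soluble classes and interchanging summation and integration, we find
\begin{equation}\label{eq:NF}
  N_F\le\frac{64H^2}{|D|}\max_I\sum_{\Delta\in I,\ \Delta\ne0}\nu_F(\Delta),
\end{equation}
where $I$ runs over intervals of length $12|D|H$ in $[-78H^3,78H^3]$.

Define a multiplicative function $g$ by
\[
  g(p^j)=\begin{cases}
    2&\text{if }p\mid D,\\
    0&\text{if }j=1,\ p\nmid h\text{ and }(D/p)=-1,\\
    \sqrt2&\text{otherwise}.
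  \end{cases}
\]
We claim that
\begin{equation}\label{eq:nu}
  \nu_F(\Delta)\ll2^{-\omega(D)/2}\,g(|\Delta|)\,\rho_F(\Delta).
\end{equation}
If $p\nmid h$ and $(D/p)=-1$, then $p\mid G(\bw)$ implies $p^2\mid G(\bw)$. So
$\nu_F(\Delta)=0$ whenever $g(|\Delta|)=0$. In all other cases
$g(|\Delta|)=2^{(\omega(\Delta)+\omega(\delta))/2}$ with $\delta=(\Delta,D)$.
Since $\nu_F(\Delta)\le\rho_F(\Delta)$, Lemma \ref{lem:signs} remains true
with the power of $2$ replaced by its square root. As
$t\ge\omega(D)-\omega(\delta)-\omega(h)$, this gives \eqref{eq:nu}.

Now fix $\bv\in\ZZ^2/M\ZZ^2$, and put $\delta=(G(\bv),D)$ and $k=|D|/\delta$.
A non-zero $\Delta\in I$ with $\Delta\equiv G(\bv)\pmod D$ has the form
$\pm\delta n$ with $n\ge1$, and $g(|\Delta|)\le2^{\omega(\delta)}g(n)$. For
each sign, $n$ lies in a reduced residue class modulo $k$ and in an interval
$(x-y,x]$ with $y=13kH\le x\le78H^3$. Lemma \ref{lem:shiu} applies. Since
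$k/\phi(k)\ll\exp(\sum_{p\mid k}g(p)/p)$, it gives
\begin{equation}\label{eq:aftershiu}
  \sum_{\substack{\Delta\in I,\ \Delta\ne0\\
  \Delta\equiv G(\bv)\ (\mathrm{mod}\ D)}}g(|\Delta|)
  \ll2^{\omega(\delta)}\frac HL\exp\Biggl(\sum_{p\le H}\frac{g(p)}p\Biggr).
\end{equation}
By Mertens' theorem,
\begin{equation}\label{eq:mertens}
  \sum_{p\le H}\frac{g(p)}p\le\frac{\log L}{\sqrt2}
  +\frac1{\sqrt2}\sum_{2<p\le H}\frac1p\leg Dp+\sum_{p\mid D}\frac2p+O(1).
\end{equation}
Write $\cont F=(a,b,c)$. If $q\mid D$ and $q\nmid\cont F$, then modulo $q$ the
form $G$ is a non-zero multiple of the square of a non-zero linear form, so
its zeros have density $1/q$. The Chinese remainder theorem now shows that
\begin{equation}\label{eq:sumv}
  \sum_{\bv\in\ZZ^2/M\ZZ^2}2^{\omega(\delta)}
  \le|D|\,2^{\omega(\cont F)}\prod_{q\mid D}\left(1+\frac1q\right).
\end{equation}
Combining \eqref{eq:NF}--\eqref{eq:sumv}, we obtain
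$N_F\ll H^3L^{1/\sqrt2-1}W(F)$, where
\[
  W(F)=2^{\omega(\cont F)-\omega(D)/2}
  \exp\Biggl(\sum_{p\mid D}\frac3p
  +\frac1{\sqrt2}\sum_{2<p\le H}\frac1p\leg Dp\Biggr).
\]
Lemma \ref{lem:glob} will therefore follow from the estimate
\begin{equation}\label{eq:W}
  \sum_FW(F)\ll H^3L^{1/\sqrt2-1},
\end{equation}
where $F$ runs over the forms with $|F|\le H$ and non-square discriminant.

To prove \eqref{eq:W}, let $P$ be the product of the odd primes up to $L/4$,
so that $P\le H^{1/2}$. A non-zero integer $n$ with $|n|\le5H^2$ has $O(L)$
prime factors, whence
\begin{equation}\label{eq:bigprimes}
  \sum_{p\mid n,\ p>L/4}\frac1p\ll1.
\end{equation}
Call $F$ \emph{bad} if $\cont F$ has a prime factor exceeding $L/4$, or if
\begin{equation}\label{eq:bad}
  \Biggl|\sum_{L^2<p\le H^{1/4}}\frac1p\leg Dp\Biggr|>1.
\end{equation}
The first alternative holds for $O(H^3L^{-2})$ forms. By \eqref{eq:modp}, the
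mean of $(D/p)$ over the forms modulo $p$ lies between $0$ and $1/p$. So for
distinct odd primes $p,q\le H^{1/4}$ we have
\[
  \sum_{|F|\le H}\leg D{pq}\ll\frac{H^3}{pq}+H^2pq.
\]
Hence the square of the sum in \eqref{eq:bad}, summed over all $|F|\le H$, is
$O(H^3L^{-2})$. Altogether there are $O(H^3L^{-2})$ bad forms. Mertens'
theorem and \eqref{eq:bigprimes} give $W(F)\ll2^{\omega(\cont F)}L^{3/4}$ for
every $F$. Also
\[
  \sum_F16^{\omega(\cont F)}\ll\sum_{j\le H}16^{\omega(j)}(H/j)^3\ll H^3.
\]
By H\"older's inequality with exponents $4/3$ and $4$, the bad forms
contribute $O(H^3L^{-3/4})$ to \eqref{eq:W}, which is satisfactory.

Suppose now that $F$ is not bad. The primes in $(L/4,L^2]$ and in
$(H^{1/4},H]$ have bounded sum of reciprocals. Using \eqref{eq:bigprimes}, we
therefore get
\[
  W(F)\ll2^{-\omega'(D)/2}\prod_{p\mid P}w_p(F).
\]
Here $\omega'(D)$ counts the prime factors of $D$ in $(L/4,H^{1/4}]$, and
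\[
  w_p(F)=\begin{cases}
    \exp\bigl((D/p)/(\sqrt2\,p)\bigr)&\text{if }p\nmid D,\\
    2^{-1/2}\exp(3/p)&\text{if }p\mid D\text{ and }p\nmid\cont F,\\
    2^{1/2}\exp(3/p)&\text{if }p\mid\cont F.
  \end{cases}
\]
The weight $w_p(F)$ depends only on $F$ modulo $p$. Put $\mu=1-1/\sqrt2$. By
\eqref{eq:modp}, the mean of $w_p$ is $1-\mu/p+O(p^{-2})$.

Fix $a$, $b$ and the residue class of $c$ modulo $P$. Note that $a\ne0$, as
$D$ is not a square. If $p>L/4$ and $p\nmid a$, then $p\mid D$ holds for just
one class of $c$ modulo $p$. Let $\mathcal P$ be any set of primes in
$(L/4,H^{1/4}]$. By the upper bound sieve \cite[Theorem 2.2]{HR} and
\eqref{eq:bigprimes} with $n=a$, the number of $|c|\le H$ in our class for
which $D$ has no prime factor in $\mathcal P$ is
\[
  \ll\frac HP\prod_{p\in\mathcal P}\left(1-\frac1p\right),
\]
uniformly in $\mathcal P$. Choose $\mathcal P$ at random, including each prime
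independently with probability $\mu$. A given $D$ has no prime factor in
$\mathcal P$ with probability $2^{-\omega'(D)/2}$. Taking expectations, we
obtain
\[
  \sum_c2^{-\omega'(D)/2}\ll\frac HP
  \prod_{L/4<p\le H^{1/4}}\left(1-\frac\mu p\right).
\]
Each class of $F$ modulo $P$ allows $O(H^2/P^2)$ pairs $(a,b)$. So the forms
that are not bad contribute
\[
  \ll H^3\prod_{p\mid P}\left(1-\frac\mu p+O(p^{-2})\right)
  \prod_{L/4<p\le H^{1/4}}\left(1-\frac\mu p\right)\ll H^3L^{-\mu}
\]
to \eqref{eq:W}. This establishes \eqref{eq:W}, and with it Lemma
\ref{lem:glob} and Theorem \ref{thm:main}.

\section{The density of equations with one class per genus}\label{sec:genus}
For Theorem \ref{thm:sharp} we need a lower bound to match Lemma
\ref{lem:glob}. We keep the notation $\eta$, $z$, $X$, $\mathcal D$ and $r(D)$
of section \ref{sec:local}. Since $\eta$ may be taken arbitrarily small, the
following result is enough.

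\begin{lemma}\label{lem:sharp}
If $H$ is large in terms of $\eta$ and $\theta(X)\ge L^{-\eta}$, then
\[
  \Nglob(H)\gg H^6L^{\sqrt2-2-10\eta}.
\]
\end{lemma}

The proof rests on a partial converse to Lemma \ref{lem:signs}. Let
$D\in\mathcal D$ have $s$ prime factors, and let $K=\QQ(\sqrt D)$. For $n$
coprime to $D$ put
\[
  \chi(n)=\left(\leg nq\right)_{q\mid D}\in\{\pm1\}^s,
\]
and let $E$ be the subgroup of $\{\pm1\}^s$ of vectors whose coordinates have
product $1$. An odd prime $p\nmid D$ is split if and only if $\chi(p)\in E$.
We use two classical facts (see \cite[\S\S10 and 12]{Zagier}). First, every
form of discriminant $D$ can be written as
$\Nm(w_1\alpha_1+w_2\alpha_2)/\Nm\mathfrak a$, where $\alpha_1,\alpha_2$ is a
basis of an integral ideal $\mathfrak a$ of $K$ coprime to $D$. Secondly, if
$D$ has one class per genus, then the map
$\mathfrak c\mapsto\chi(\Nm\mathfrak c)$ on ideals coprime to $D$ induces an
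isomorphism from the narrow class group of $K$ onto $E$.

\begin{lemma}\label{lem:converse}
Let $D\in\mathcal D$ have one class per genus. Let $\Delta=p_1\cdots p_n$ be a
product of distinct split primes such that $\chi(p_1),\dots,\chi(p_n)$
generate $E$. Then every $Q$ with invariants $D$ and $\Delta$ has a zero in
$\ZZ^2$.
\end{lemma}
\begin{proof}
Identify $\ZZ^2$ with an ideal $\mathfrak a$ as above, in such a way that
$G(\xi)=\Nm\xi/\Nm\mathfrak a$. Let $\lambda\in\mathfrak a$ correspond to
$\bl$, so that $\Nm\lambda\equiv\Delta\Nm\mathfrak a\pmod D$. For $q\mid D$,
let $\mathfrak q$ be the prime ideal above $q$. It suffices to find
$\xi\in\mathfrak a$ with
\begin{equation}\label{eq:xi}
  \Nm\xi=\Delta\Nm\mathfrak a,\qquad
  \xi\equiv\lambda\pmod{\mathfrak q}\quad(q\mid D).
\end{equation}
Indeed, we then have $D\mid G(\xi-\lambda)$. By Lemma \ref{lem:rho} the number
$\xi$ corresponds to a vector $\bl+M\bx$ with $\bx\in\ZZ^2$, and
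\eqref{eq:square} gives $Q(\bx)=0$.

Let $\mathfrak n$ be an integral ideal of norm $\Delta$. Conjugation acts
trivially modulo $\mathfrak q$, so
$\Nm\lambda\equiv\lambda^2\pmod{\mathfrak q}$. Hence
$\Nm(\mathfrak{an})=\Delta\Nm\mathfrak a$ is a non-zero square modulo every
$q\mid D$, and $\mathfrak{an}$ has a generator $\xi_0$ of positive norm. We
have $\xi_0^2\equiv\lambda^2\pmod{\mathfrak q}$ for each $q\mid D$. Let
$\mathfrak r$ be the product of those $\mathfrak q$ for which
$\xi_0\equiv-\lambda\pmod{\mathfrak q}$.

The narrow class group is killed by $2$ and is generated by the prime factors
of $\mathfrak n$. So there is a divisor $\mathfrak b$ of $\mathfrak n$ for
which $\mathfrak{br}$ is principal, say $\mathfrak{br}=(\beta)$. Put
$\xi=\xi_0\bar\beta/\beta$. Then $\Nm\xi=\Nm\xi_0$, and
$(\xi)=\mathfrak{an}\bar{\mathfrak b}\mathfrak b^{-1}\subseteq\mathfrak a$. If
$\mathfrak q\nmid\mathfrak r$, then $\beta$ is a unit at $\mathfrak q$, so
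$\bar\beta/\beta\equiv1\pmod{\mathfrak q}$. If $\mathfrak q\mid\mathfrak r$,
then $\beta/\sqrt D$ is a unit at $\mathfrak q$, so
$\bar\beta/\beta\equiv-1\pmod{\mathfrak q}$. Thus $\xi$ satisfies
\eqref{eq:xi}.
\end{proof}

To prove Lemma \ref{lem:sharp}, we count equations to which Lemma
\ref{lem:converse} applies. Put
\[
  \ell=\log L,\qquad s=s(X)=\ell/\sqrt2+O(1),\qquad\Lambda=(1-2\eta)\ell,
\]
and let $Y$ be the largest power of $2$ not exceeding $H^{1/(10\ell)}$. A
product of at most $\ell$ primes from $(z,Y]$ is at most $H^{1/10}$, and
\begin{equation}\label{eq:zY}
  \sum_{z<p\le Y}\frac1p=(1-\eta+o(1))\ell.
\end{equation}
Suppose that $\mathcal P$ is a set of primes in $(z,Y]$ with
$\sum_{p\in\mathcal P}1/p\ge\Sigma+1/2$, where $\Sigma>0$. Let $j\le\ell$, and
let $m$ run over the products of $j$ distinct primes from $\mathcal P$.
Choosing the primes one at a time and using $j/z\le1/2$, we see that
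\begin{equation}\label{eq:products}
  \sum_m\frac1m\ge\frac{\Sigma^j}{j!}.
\end{equation}

We first count discriminants. Take $D=mp$, where $m$ is a product of $s-1$
distinct primes from $(z,Y]$, and $p\equiv m\pmod4$ lies in $(X/m,2X/m]$. By
\eqref{eq:zY} and \eqref{eq:products}, this produces
$\gg H^2L^{-1}\Lambda^{s-1}/(s-1)!$ elements of $\mathcal D$ with
$\omega(D)=s$. Note that $\Lambda^{s-1}/(s-1)!\ge1$. By our hypothesis on
$\theta(X)$ and Lemma \ref{lem:regular}, there are therefore
\begin{equation}\label{eq:countD}
  \gg\frac{H^2}{L^{1+\eta}}\cdot\frac{\Lambda^{s-1}}{(s-1)!}
\end{equation}
regular $D\in\mathcal D$ that have $s$ prime factors and one class per genus.

Fix such a $D$. Let $\epsilon\in\{\pm1\}^s$, and let $y\in[z,H^3]$ be a power
of $2$. Expanding the product $\prod_{q\mid D}\frac12(1+\epsilon_q(p/q))$ and
using \eqref{eq:regular}, we get
\begin{equation}\label{eq:equi}
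  \sum_{\substack{y<p\le2y,\ p\nmid D\\ \chi(p)=\epsilon}}\frac1p
  =2^{-s}\bigl(T(1,y)+O(L^{-2})\bigr)+O(s/y)
  =2^{-s}T(1,y)\bigl(1+O(L^{-1})\bigr).
\end{equation}
With \eqref{eq:zY} this gives
\begin{equation}\label{eq:equi2}
  \sum_{\substack{z<p\le Y,\ p\nmid D\\ \chi(p)=\epsilon}}\frac1p
  \ge2^{-s}(\Lambda+1).
\end{equation}

Next we count forms of discriminant $D$. Let $j=\lfloor\ell\rfloor$, and let
$m$ be a product of $j$ distinct split primes from $(z,Y]$. Let $y$ be the
power of $2$ with $H/16\le my<H/8$. By \eqref{eq:equi} there are $\gg H/(mL)$
split primes $p\in(y,2y]$. For each of them put $a=mp$, so that $H/16<a<H/4$.
The congruence $b^2\equiv D\pmod{4a}$ has $2^{j+1}$ solutions with
$-a<b\le a$, and $c=(b^2-D)/(4a)$ then satisfies $0<|c|\le H/2$. By
\eqref{eq:equi2} we may apply \eqref{eq:products} to the split primes with
$\Sigma=\Lambda/2$. Stirling's formula now yields
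\begin{equation}\label{eq:countF}
  r(D)\gg\frac HL\cdot\frac{\Lambda^j}{j!}\gg HL^{-3\eta}.
\end{equation}

Finally, fix one of these forms $F$. Let $\mathcal M$ be the set of products
$p_1\cdots p_{s-1}$ of primes in $(z,Y]$ for which
$\chi(p_1),\dots,\chi(p_{s-1})$ is a basis of $E$. The number of ordered bases
of $E$ is at least $\frac14\,2^{(s-1)^2}$, so \eqref{eq:equi2} gives
\[
  \sum_{m\in\mathcal M}\frac1m
  \ge\frac{2^{(s-1)^2}(2^{-s}\Lambda)^{s-1}}{4\,(s-1)!}
  =\frac{(\Lambda/2)^{s-1}}{4\,(s-1)!}.
\]
For $m\in\mathcal M$, every translation class counted in
\eqref{eq:largeprime} contains a polynomial with $|Q|\le H$, by Lemma
\ref{lem:small}. This polynomial has an integer zero by Lemma
\ref{lem:converse}. So the form $F$ contributes
\begin{equation}\label{eq:countQ}
  \gg\frac{H^3}L\cdot\frac{(\Lambda/2)^{s-1}}{(s-1)!}
\end{equation}
to $\Nglob(H)$. Multiplying \eqref{eq:countD}, \eqref{eq:countF} and
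\eqref{eq:countQ}, we arrive at
\[
  \Nglob(H)\gg\frac{H^6}{L^{2+4\eta}}
  \left(\frac{(\Lambda/\sqrt2)^{s-1}}{(s-1)!}\right)^2.
\]
Since $s=\ell/\sqrt2+O(1)$, Stirling's formula shows that the expression in
brackets is $\gg L^{1/\sqrt2-3\eta}$. Lemma \ref{lem:sharp} follows, and so
does Theorem \ref{thm:sharp}.

\end{document}
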